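# The classification of log-linear models with maximum likelihood degree one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the positively scaled toric varieties of maximum likelihood degree one. Equivalently, we classify the log-linear models with rational maximum likelihood estimator and the toric patches with rational linear precision. Every such model is a chain of binomial experiments, and the polytopes that occur are exactly those of toric complete intersection singularities. The problem was open in every dimension $n\ge3$. As consequences, we prove the Clarke–Cox conjecture on strict linear precision and answer their question on the positive part of the Horn matrix. The proof computes the self-intersection number of the positive orthant in twisted homology and determines where it can vanish.

## 1. Introduction

Let $A\subset\mathbb Z^n$ be a finite set that affinely generates $\mathbb Z^n$, let $w\in\mathbb R_{>0}^A$, and put $f=\sum_{a\in A}w_at^a$. The *log-linear model* $\mathcal M_{A,w}$ consists of the distributions
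$$p_a=w_at^a/f(t),\qquad t\in\mathbb R^n_{>0}.$$
Its Zariski closure is a scaled toric variety. Every log-linear model with an integer design matrix takes this form after we merge repeated columns, add their weights, and pass to the lattice they affinely generate.

The *maximum likelihood (ML) degree* is the number of complex critical points of the likelihood for generic data. It equals one exactly when the maximum likelihood estimator (MLE) is a rational function of the data [H2, DMS]. By Garcia-Puente and Sottile [GS], this is also equivalent to *rational linear precision* of Krasauskas's toric patch [K] of shape $(A,w)$.

### Previous results

- Graf von Bothmer, Ranestad and Sottile [BRS] classified the pairs $(A,w)$ of ML degree one for $n=2$.
- Huh [H2] proved that every variety of ML degree one has a Horn parametrization; see also [DMS]. This does not determine which pairs $(A,w)$ occur.
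- Classifications are known within special families: graphical models [GMS], two-way quasi-independence models [CS], and Lawrence lifts of totally unimodular matrices with even circuits. The last is due to Brysiewicz and Maraj [BM] and is our starting point.
- Examples come from toric fiber products [AKK], multinomial staged trees [DDPS], and a generalized running intersection property [CLR].

In November 2026, Duarte et al. [D+] classified the three-dimensional examples that are codimension zero toric fiber products. They record the general classification as open in dimension three and higher. We solve it in all dimensions.

### Main theorem

For $i=1,\dots,n$, let $\ell_i$ be an affine function of $x_1,\dots,x_{i-1}$ with integer coefficients. Let $P_0$ be a point and put
$$P_i=\{(x,x_i):x\in P_{i-1},\ 0\le x_i\le\ell_i(x)\}.$$
We require each $\ell_i$ to be nonnegative and not identically zero on $P_{i-1}$. Then $P_i$ is an $i$-dimensional lattice polytope. A *Nakajima polytope* is a polytope lattice equivalent to such a $P_n$.

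**Theorem 1.** *The model $\mathcal M_{A,w}$ has ML degree one if and only if, after an affine automorphism of $\mathbb Z^n$, there are $\ell_1,\dots,\ell_n$ as above and constants $c_0,\dots,c_n>0$ with*
$$A=P_n\cap\mathbb Z^n,\qquad w_x=c_0\prod_{i=1}^n\binom{\ell_i(x)}{x_i}c_i^{x_i}.\tag{1}$$
*In that case the model consists of the laws of the random vectors $X$ with*
$$X_i\mid X_1,\dots,X_{i-1}\ \sim\ \mathrm{Binomial}(\ell_i(X),\theta_i),\qquad\theta\in(0,1)^n.$$
*For data with mean $\bar x$, the MLE is $\hat\theta_i=\bar x_i/\ell_i(\bar x)$.*

The "if" direction is easy and essentially known [DDPS]. The converse is new. In Section 7 we deduce:

- a characterization by complete intersections, and uniqueness of the weights;
- the description of the Horn matrix asked for in [CC] and [DDPS, Question 1];
- the conjecture [CC, Conjecture 4.8] on strict linear precision;
- one-cycle convergence of iterative proportional scaling for every partition model with rational MLE, in a suitable representation;
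- a polynomial-time test for ML degree one;
- the classification of [BM] for Lawrence lifts of arbitrary integer matrices.

### The key step

Let $T=(\mathbb C^*)^n$. For a nonzero Laurent polynomial $f$, put
$$U_f=T\setminus V(f),\qquad e(f)=(-1)^n\chi(U_f).$$
Following [NP], call a real Laurent polynomial *completely nonvanishing* if none of its initial forms $\mathrm{in}_vf$, $v\in\mathbb R^n$, has a zero in $\mathbb R^n_{>0}$. This includes $\mathrm{in}_0f=f$. Polynomials with positive coefficients are completely nonvanishing. The property passes to products, real factors and initial forms, and it is invariant under monomial changes of coordinates.

**Theorem 2.** *Let $n\ge1$, and let $f$ be squarefree and completely nonvanishing with $e(f)=1$. Then the Newton polytope of $f$ has lattice width one.*

A positivity hypothesis is necessary. The irreducible conic $1+t_1^2+t_2^2-2t_1-2t_2-2t_1t_2$ from [BRS] has $e=1$ and width two. We do not classify arbitrary complex scalings.

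The idea of the proof is as follows. The twisted self-intersection number of $\mathbb R^n_{>0}$ is a generating function $h_P$ of affine functions that are nonnegative on the Newton polytope $P$. When the twisted homology has rank one, $h_P$ can vanish only at special monodromies, so it is a product of binomials and their inverses. One coefficient of $\log h_P$ then shows that the constant function $1$ is a sum of nonconstant integral affine functions that are nonnegative on $P$. This forces width one.

## 2. Results used

**Euler characteristic.** The ML degree of $\mathcal M_{A,w}$ equals $e(f)$ [H1, Theorem 1].

If $U_f$ is invariant under a positive-dimensional subtorus, then it has $\mathbb C^*$ as a direct factor and $e(f)=0$. In particular, $e(f)=1$ implies that the Newton polytope has dimension $n$.

**Birch's theorem.** For each $\bar x$ in the interior of $\mathrm{conv}(A)$, exactly one distribution in $\mathcal M_{A,w}$ has mean $\bar x$. It is the MLE for all positive data with mean $\bar x$.

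**Twisted homology** [AK, KY]. Let $L$ be a rank one local system on a smooth $n$-dimensional complex variety $U$, and write $H^{lf}$ for locally finite homology.

- Poincaré duality identifies the natural map $H_n(U,L)\to H_n^{lf}(U,L)$ with $H^n_c(U,L)\to H^n(U,L)$.
- The intersection pairing $H_n(U,L)\times H_n^{lf}(U,L^\vee)\to\mathbb C$ is perfect. For transverse cycles it is the sum, over intersection points, of the local sign times the product of the two coefficients.
- If $L$ is spanned by the branches of a multivalued function $\Phi$ and $\omega$ is a holomorphic $n$-form, then $\int_C\Phi\omega$ depends only on the class of $C$ in $H_n(U,L)$.

**Perverse sheaves on tori.** The following are due to Gabber and Loeser [GL]. For complex coefficients, see [LMW, Corollary 1.3 and Theorem 5.5]. Let $\mathcal K$ be a perverse sheaf on $T$.

- **(GL1)** For all $N$ in a nonempty Zariski open set of rank one local systems on $T$, we have $H^i(T,\mathcal K\otimes N)=0$ for $i\ne0$. In particular $\chi(T,\mathcal K)\ge0$.
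- **(GL2)** If $\mathcal K$ is simple and $\chi(T,\mathcal K)=0$, then $\mathcal K\cong N\otimes\pi^*\mathcal K'[d]$. Here $\pi$ is the quotient by a subtorus of dimension $d>0$, $\mathcal K'$ is perverse, and $N$ is a rank one local system.

## 3. The self-intersection of the positive orthant

In this section $n\ge1$, and $f=\sum w_at^a$ is completely nonvanishing with $n$-dimensional Newton polytope $P$. Write $U=U_f$ and $\Gamma=\mathbb R^n_{>0}$. After a change of sign, $f>0$ on $\Gamma$.

### 3.1. A generating function

Let $\mathrm{Aff}\cong\mathbb Z^{n+1}$ be the group of affine functions on $\mathbb R^n$ with integer coefficients, and let $\mathbf 1$ be the constant function $1$. Put $\mathcal Z=\mathrm{Hom}(\mathrm{Aff},\mathbb C^*)$. We write $z^u$ for the value of $z\in\mathcal Z$ on $u$, and $q=z^{\mathbf 1}$. Define
$$S(P)=\{u\in\mathrm{Aff}:u\ge0\text{ on }P\},\qquad u_v=\langle v,\cdot\rangle-\min_P\langle v,\cdot\rangle,$$
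$$h_P(z)=\sum_{v\in\mathbb Z^n}z^{u_v}.$$

Fix an interior point $\xi$ of $P$ such that $1,\xi_1,\dots,\xi_n$ are linearly independent over $\mathbb Q$. We work in the field of formal series $\sum c_uz^u$ whose support meets each set $\{u:u(\xi)\le R\}$ in a finite set. This field contains $h_P$ and all rational functions on $\mathcal Z$.

Fix a smooth complete fan $\Sigma$ refining the inner normal fan of $P$. Then $v\mapsto u_v$ is additive on each cone of $\Sigma$. For each primitive ray generator $v$ put $z_v=z^{u_v}$. Let $\mathcal Z^\circ\subset\mathcal Z$ be the set where all $z_v\ne1$.

Choose $\varphi\in\mathbb R^n$ outside all hyperplanes spanned by cones of $\Sigma$. For a maximal cone $\sigma$ with generators $v_1,\dots,v_n$, write $\varphi=\sum_j\varphi_j^\sigma v_j$.

**Lemma 3.** *We have*
$$h_P(z)=\sum_{\sigma}\frac{\prod_{j:\varphi^\sigma_j<0}z_{v_j}}{\prod_{j=1}^n(1-z_{v_j})},\tag{2}$$
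*where $\sigma$ runs over the maximal cones. Thus $h_P$ is a rational function, regular on $\mathcal Z^\circ$. It satisfies $h_P(z^{-1})=(-1)^nh_P(z)$, and it vanishes along the divisor $q=1$.*

*Proof.* Assign $v\in\mathbb Z^n$ to the unique $\sigma$ whose interior contains $v+\delta\varphi$ for all small $\delta>0$. The vectors assigned to $\sigma$ are the integer combinations $\sum k_jv_j$ with $k_j\ge0$ if $\varphi_j^\sigma>0$ and $k_j\ge1$ if $\varphi_j^\sigma<0$. Summing geometric series gives (2). Comparing (2) for $\varphi$ and $-\varphi$ gives the symmetry.

Each element of $S(P)$ is uniquely $u_v+k\mathbf 1$ with $k\ge0$. Hence
$$h_P=(1-q)\sum_{u\in S(P)}z^u.$$
The sum is the lattice point generating function of a pointed rational cone. It can be written with denominator $\prod(1-z^u)$, where $u$ runs over the primitive generators of the extreme rays. These are the facet equations of $P$, which are nonconstant. So the sum has no pole along $q=1$. ∎

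### 3.2. A twisted cycle

Given $z\in\mathcal Z$, choose $(\mu,s)\in\mathbb C^{n+1}$ with
$$z^{\langle v,\cdot\rangle+k}=\exp\big(2\pi i(\langle v,\mu\rangle+ks)\big)\quad\text{for all }(v,k)\in\mathbb Z^{n+1}.$$
Let $L_z$ be the local system on $U$ spanned by the branches of $\Phi=t^\mu f^{-s}$. Its dual is $L_{z^{-1}}$.

Orient $\Gamma$ by $\frac{dt}t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}$, and equip it with the branch of $\Phi$ given by real logarithms. This defines a class $\Gamma_z\in H_n^{lf}(U,L_z)$. Another choice of $(\mu,s)$ multiplies $\Phi$ by a single-valued function $t^af^{-k}$, and this identifies the resulting pairs $(L_z,\Gamma_z)$.

The next proposition is a toric version of the regularization and intersection computations of Kita and Yoshida [KY]; compare also [Mi].

**Proposition 4.** *For every $z\in\mathcal Z^\circ$ there is a class $C_z\in H_n(U,L_z)$ such that:*

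*(a) its image in $H_n^{lf}(U,L_z)$ is $\Gamma_z$;*

*(b) $C_z\ne0$;*

*(c) $C_z\cdot\Gamma_{z^{-1}}=\pm h_P(z)$.*

*Proof.* **Exponents.** For each ray generator $v$, put $\lambda_v=\langle v,\mu\rangle-s\min_P\langle v,\cdot\rangle$, so that $e^{2\pi i\lambda_v}=z_v$. Let $a/k$ be a rational interior point of $P$, with $a\in\mathbb Z^n$ and $k$ a positive integer. Adding $(a,k)$ to $(\mu,s)$ fixes $z$ and increases $\lambda_v$ by $ku_v(a/k)>0$. So we may assume $\operatorname{Re}\lambda_v>0$ for all $v$.

**Charts.** Order the rays of $\Sigma$. For a cone $\tau$ with ordered generators $v_1,\dots,v_k$, let
$$\iota_\tau:(\mathbb C^*)^k\to T,\qquad y\mapsto y_1^{v_1}\cdots y_k^{v_k},$$
be the product of the corresponding one-parameter subgroups. It is a closed embedding, and
$$\iota_\tau^*\Phi=y_1^{\lambda_{v_1}}\cdots y_k^{\lambda_{v_k}}f_\tau(y)^{-s},\qquad f_\tau(y)=\sum_aw_a\prod_jy_j^{u_{v_j}(a)}.\tag{3}$$

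Let $y\in[0,1]^k$, and let $v$ be the sum of those $v_j$ with $y_j=0$. Then $f_\tau(y)$ is a positive multiple of a value of $\mathrm{in}_vf$ on $\Gamma$. Hence $f_\tau$ has no zero on $[0,1]^k$.

By compactness there is $\varepsilon\in(0,1)$ such that no $f_\tau$ vanishes on $\Omega^k$, where $\Omega\subset\mathbb C$ is the closed $2\varepsilon$-neighbourhood of $[0,1]$. Thus $\iota_\tau$ maps $(\Omega\setminus0)^k$ properly into $U$. Since $\Omega^k$ is convex, $f_\tau^{-s}$ has a single-valued branch on it that extends the branch given by the real logarithm.

By (3), a product of chains in $\Omega\setminus0$ with coefficients $y^{\lambda_{v_j}}$ therefore pushes forward to a chain in $U$ with coefficients in $L_z$. This is compatible with passing to a face of $\tau$ by setting $y_j=1$.

**Chains in one variable.** Let $O$ be the circle $|y|=\varepsilon$, traversed with $\arg y$ going from $0$ to $2\pi$. With coefficients $y^{\lambda_v}$, define
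$$\gamma_v=[\varepsilon,1]+\frac{1}{z_v-1}O,\qquad\eta_v=(0,1].$$
The first chain is compact and the second is locally finite. Since $\partial O=(z_v-1)[\varepsilon]$, both have boundary $[1]$.

The locally finite $2$-chain $B_v=\{0<|y|\le\varepsilon,\ 0\le\arg y\le2\pi\}$ has boundary $O-(z_v-1)(0,\varepsilon]$. Hence
$$\gamma_v-\eta_v=\frac{\partial B_v}{z_v-1}.\tag{4}$$
For $g$ holomorphic near $\Omega$, termwise integration on $|y|\le\varepsilon$ gives
$$\int_{\gamma_v}y^{\lambda_v}g(y)\frac{dy}y=\int_0^1y^{\lambda_v}g(y)\frac{dy}y.\tag{5}$$

**The cycle.** Consider the augmented simplicial chain complex of $\Sigma$, with $k$-dimensional cones in degree $k$. Because $\partial\gamma_v=[1]$, the assignment
$$\tau\mapsto(\iota_\tau)_*(\gamma_{v_1}\times\dots\times\gamma_{v_k})$$
is a chain map from this complex to the twisted cubical chains on $U$.

For a maximal cone put $\det\sigma=\det(v_1,\dots,v_n)=\pm1$. The sum $\sum_\sigma(\det\sigma)\sigma$ is a cycle, since each wall occurs twice with opposite signs. We define $C_z$ by its image:
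$$C_z=\sum_\sigma(\det\sigma)\,(\iota_\sigma)_*(\gamma_{v_1}\times\dots\times\gamma_{v_n}).$$

**Proof of (a).** Replace $\gamma_v$ by $\eta_v$, one ray at a time. By (4), each replacement changes the chain map by a homotopy in locally finite chains. The homotopy is zero on cones not containing $v$. On a cone with $v$ in position $j$, it puts $(-1)^{j-1}B_v/(z_v-1)$ in that position.

After all replacements the cycle is $\sum_\sigma(\det\sigma)(\iota_\sigma)_*(0,1]^n$. This represents $\Gamma_z$, because the sets $\iota_\sigma((0,1]^n)=\exp(-\sigma)$ subdivide $\Gamma$ and $\iota_\sigma^*\frac{dt}t=(\det\sigma)\frac{dy}y$.

**Proof of (b).** For $a$ in the support of $f$, the function $\psi_a=t^a/f$ is regular on $U$. Its pullback $\prod_jy_j^{u_{v_j}(a)}/f_\sigma(y)$ is holomorphic near $\Omega^n$. By (5) and Fubini's theorem, every polynomial $G$ satisfies
$$\int_{C_z}G(\psi)\,\Phi\,\frac{dt}t=\int_\Gamma G(\psi)\,\Phi\,\frac{dt}t.$$

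By (3), $\Phi\frac{dt}t$ is a nonzero finite complex measure on $\Gamma$. The map $\psi=(\psi_a)$ is real-valued, continuous and bounded on $\Gamma$. It is injective there because $\dim P=n$. So the pushforward of the measure under $\psi$ is nonzero and compactly supported. By the Stone–Weierstrass theorem, one of its moments is nonzero. Hence $C_z\ne0$.

**Proof of (c).** Take $\varphi$ as in Lemma 3 and very small. For $0\le r\le1$, the translate $e^{ir\varphi}\Gamma$ lies in $\bigcup_\sigma\iota_\sigma((\Omega\setminus0)^n)\subset U$. This is a proper homotopy. So $\Gamma'=e^{i\varphi}\Gamma$, with the continued branch of $\Phi^{-1}$, represents $\Gamma_{z^{-1}}$.

In the coordinates $y$ on $T$ given by $\iota_\sigma$, the set $\Gamma'$ is defined by $\arg y_j=\varphi^\sigma_j$ for all $j$. Since all $\varphi_j^\sigma$ are small and nonzero, $\Gamma'$ meets the $\sigma$-term of $C_z$ only in $O^n$. The intersection is transverse and consists of the single point $y_j=\varepsilon e^{i\varphi_j^\sigma}$. Its sign depends only on $n$, because the coordinates are holomorphic and $\det\sigma$ enters both orientations.

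At this point, the argument of $y_j$ on $O$ is $\varphi_j^\sigma$ if $\varphi_j^\sigma>0$, and $\varphi_j^\sigma+2\pi$ otherwise. On $\Gamma'$ it is always $\varphi_j^\sigma$. The factors $f_\sigma^{-s}$ and $f_\sigma^{s}$ cancel. So the product of the coefficients is
$$\frac{\prod_{j:\varphi_j^\sigma<0}z_{v_j}}{\prod_j(z_{v_j}-1)}.$$
Summing over $\sigma$ and using (2) proves (c). ∎

Call $z$ *good* if $H^n_c(U,L_z)\to H^n(U,L_z)$ is an isomorphism of one-dimensional spaces.

**Corollary 5.** *If $z\in\mathcal Z^\circ$ is good, then $h_P(z)\ne0$.*

*Proof.* By (a), (b) and goodness, $\Gamma_z$ spans the line $H_n^{lf}(U,L_z)$. By (b), $C_{z^{-1}}$ spans the dual line $H_n(U,L_{z^{-1}})$. So their intersection number is nonzero. By (c) and Lemma 3, it equals $\pm h_P(z)$. ∎

## 4. Good characters

**Proposition 6.** *Let $f$ be as in Theorem 2.*

*(a) There is a finite set $E\subset\mathrm{Aff}\setminus0$ such that $z$ is good whenever $z^u\ne1$ for all $u\in E$.*

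*(b) For every $q_0\in\mathbb C^*\setminus\{1\}$, the good characters contain a nonempty Zariski open subset of the divisor $\{q=q_0\}$.*

*Proof.* Choose a smooth compactification $k:U\hookrightarrow\overline U$ with simple normal crossing boundary, such that $t_1,\dots,t_n,f$ extend to morphisms to $\mathbb P^1$. For a boundary component $D$, put
$$u_D(x)=\sum_i\mathrm{ord}_D(t_i)\,x_i-\mathrm{ord}_D(f).$$
The monodromy of $L_z$ around $D$ is $z^{u_D}$. Since $(t,f)$ embeds $U$ as a closed subvariety of $T\times\mathbb C^*$, we have $u_D\ne0$. The Künneth formula on a product of discs and punctured discs gives
$$z^{u_D}\ne1\ \Longrightarrow\ Rk_*L_z\text{ has zero stalks at all points of }D.\tag{6}$$

**(a)** Let $E$ be the set of all $u_D$. If every $z^{u_D}\ne1$, then (6) shows that $H^*_c(U,L_z)\to H^*(U,L_z)$ is an isomorphism. As $U$ is smooth and affine, the source vanishes below degree $n$ and the target vanishes above degree $n$. So both are concentrated in degree $n$, with dimension $e(f)=1$.

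**(b)** Let $j:U\hookrightarrow T$ be the inclusion. Let $L_0$ be the local system of $f^{-s}$, where $e^{2\pi is}=q_0$. The systems $L_z$ with $q=q_0$ are exactly the twists $L_0\otimes j^*N$ by rank one local systems $N$ on $T$.

Since $j$ is an affine open immersion,
$$\mathcal K_!=j_!L_0[n]\quad\text{and}\quad\mathcal K_*=Rj_*L_0[n]$$
are perverse. Both have Euler characteristic $e(f)=1$. The image $\mathcal K$ of $\mathcal K_!\to\mathcal K_*$ is the intermediate extension of $L_0[n]$. It is simple, and $\mathcal H^{-n}(\mathcal K)=j_*L_0$.

We claim that $\chi(T,\mathcal K)\ge1$. Since $f$ is squarefree, the monodromy of $L_0$ around every smooth point of $V(f)$ is $q_0^{-1}\ne1$. Smooth points are dense in $V(f)$, so $j_*L_0$ has zero stalk at every point of $V(f)$. Thus $U$ is exactly the set where $\mathcal H^{-n}(\mathcal K)$ has nonzero stalk. If $\chi(T,\mathcal K)=0$, then (GL2) makes this set invariant under a positive-dimensional subtorus. That gives $e(f)=0$, a contradiction. The claim now follows from (GL1).

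The kernel and cokernel of $\mathcal K_!\to\mathcal K_*$ have Euler characteristic $1-\chi(T,\mathcal K)\le0$. By (GL1) it is zero. Applying (GL1) to their Verdier duals shows that, after a generic twist, they have no compactly supported cohomology. So for generic $z$ with $q=q_0$, the first of the maps
$$H^n_c(U,L_z)\to H^n_c(T,Rj_*L_z)\to H^n(U,L_z)\tag{7}$$
is an isomorphism. By (GL1) for $\mathcal K_*$, the last space is one-dimensional for generic such $z$.

For the second map, let $Y$ be the preimage of $T$ under $\overline U\to(\mathbb P^1)^n$. Since $Y\to T$ is proper, the middle space in (7) is $H^n_c(Y,(Rk_*L_z)|_Y)$. The complement $\overline U\setminus Y$ is the union of those $D$ for which $u_D$ is nonconstant. For generic $z$ with $q=q_0$, all these $z^{u_D}$ differ from $1$. By (6), $Rk_*L_z$ vanishes outside $Y$. So the second map in (7) is also an isomorphism. ∎

## 5. Proof of Theorem 2

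By Lemma 3, Corollary 5 and Proposition 6(a), all zeros and poles of $h_P$ on $\mathcal Z$ lie in finitely many sets $\{z^u=1\}$ with $u\ne0$. Each irreducible component of such a set has an equation $1-\omega z^g=0$, with $g\in\mathrm{Aff}$ primitive and $\omega\in\mathbb C^*$. Replacing $(g,\omega)$ by $(-g,\omega^{-1})$ if necessary, we may assume $g(\xi)>0$. Therefore
$$h_P=c\,z^{u}\prod_j(1-\omega_jz^{g_j})^{m_j}$$
for some $c\in\mathbb C^*$, some $u\in\mathrm{Aff}$, distinct pairs $(g_j,\omega_j)$, and nonzero integers $m_j$. As series, both $h_P$ and the product have lowest term $1$. So $cz^{u}=1$.

Consider the factors with $g_j=\mathbf 1$. Each divisor $\{q=q_0\}$ meets $\mathcal Z^\circ$ in a dense open set. For $q_0\ne1$, Corollary 5 and Proposition 6(b) show that $h_P$ has neither a zero nor a pole along it. For $q_0=1$, Lemma 3 shows that $h_P$ vanishes along it. So there is exactly one factor with $g_j=\mathbf 1$, and it is $(1-q)^m$ with $m\ge1$.

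Take formal logarithms:
$$\log h_P=-\sum_j\sum_{r\ge1}\frac{m_j\omega_j^r}{r}z^{rg_j}.$$
Since $\mathbf 1$ is primitive, the coefficient of $z^{\mathbf 1}$ is $-m\ne0$. On the other hand,
$$\log h_P=\sum_{r\ge1}\frac{(-1)^{r-1}}r\Big(\sum_{v\ne0}z^{u_v}\Big)^r.$$
Hence $\mathbf 1=u_{v_1}+\dots+u_{v_r}$ for some nonzero $v_1,\dots,v_r\in\mathbb Z^n$. Every summand is nonnegative on $P$, so $0\le u_{v_1}\le1$ on $P$. Thus $P$ has width one in the direction $v_1$. ∎

## 6. Proof of Theorem 1

**Proposition 7.** *Let $f$ be completely nonvanishing with $e(f)=1$. After a monomial change of coordinates, there are $c_i\in\mathbb R^*$ and $a_{ji}\in\mathbb Z$ with the following property. Define rational functions $g_n,\dots,g_1$ recursively by*
$$g_i=1+c_it_i\prod_{j>i}g_j^{a_{ji}}.$$
*Then every real Laurent polynomial without zeros on $U_f$ has the form $c\,t^m\prod_ig_i^{b_i}$, with $c\in\mathbb R^*$, $m\in\mathbb Z^n$ and $b_i\in\mathbb Z$.*

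*Proof.* We use induction on $n$. The case $n=0$ is trivial. Replace $f$ by its squarefree part, which is again real and completely nonvanishing. By Theorem 2, after a monomial change of coordinates and multiplication by a monomial,
$$f=F_0+t_1F_1,\qquad F_0,F_1\in\mathbb R[t_2^{\pm1},\dots,t_n^{\pm1}]\setminus0.$$
Both $F_0$ and $t_1F_1$ are initial forms of $f$. So $f'=F_0F_1$ is completely nonvanishing.

We eliminate $t_1$ in the standard way (compare [BBKP]). Project $U_f$ to $(\mathbb C^*)^{n-1}$. Over $U_{f'}$ the fibres are $\mathbb C^*$ minus a point. All other fibres are $\mathbb C^*$ or empty. Hence $\chi(U_f)=-\chi(U_{f'})$, and $e(f')=1$ in $n-1$ variables.

By induction we obtain $g_2,\dots,g_n$ such that every real divisor of $f'$ has the required form. In particular,
$$F_1/F_0=c_1t^m\prod_{j>1}g_j^{a_{j1}}$$
for a monomial $t^m$ in $t_2,\dots,t_n$. Take $t_1t^m$ as the new first coordinate. Then $f=F_0g_1$, so $f$ has the required form.

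Up to units, exactly one real irreducible factor of $f$ involves $t_1$, and the others divide $F_0$. So all irreducible factors of $f$ have the required form. Finally, a Laurent polynomial without zeros on $U_f$ divides a power of $f$, by the Nullstellensatz. ∎

**Necessity in Theorem 1.** Suppose $\mathcal M_{A,w}$ has ML degree one, so $e(f)=1$. By Proposition 7, after an affine automorphism of $\mathbb Z^n$ we have $f=c_0\prod g_i^{b_i}$. Each $g_i$ is a power series in $t$ with constant term $1$. Put
$$\ell_i(x)=b_i+\sum_{j<i}a_{ij}x_j.$$
Expand the power of $g_1$ by the binomial series, then the resulting powers of $g_2$, and so on. This gives
$$f=c_0\sum_{x\in\mathbb Z_{\ge0}^n}\ \prod_{i=1}^n\binom{\ell_i(x)}{x_i}(c_it_i)^{x_i}.$$

Let $A_i$ be the set of $x\in\mathbb Z^i_{\ge0}$ for which the first $i$ binomial coefficients are nonzero. Then $A_n=A$ and $A_i\times\{0\}\subset A$, so each $A_i$ is finite. If $\ell_i(x)<0$ for some $x\in A_{i-1}$, then $(x,k)\in A_i$ for all $k\ge0$, which is impossible. Hence $\ell_i\ge0$ on $A_{i-1}$, and
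$$A_i=\{(x,k):x\in A_{i-1},\ 0\le k\le\ell_i(x)\}.$$
Since $A$ is $n$-dimensional, $\ell_i$ is not identically zero on $A_{i-1}$. By induction on $i$, we get $\mathrm{conv}(A_i)=P_i$ and $A_i=P_i\cap\mathbb Z^i$.

It remains to check signs. We have $c_0=w_0>0$. Choose $x\in A_{i-1}$ with $\ell_i(x)>0$. The ratio of the weights at $(x,1,0,\dots,0)$ and $(x,0,0,\dots,0)$ is $\ell_i(x)c_i$. So $c_i>0$, and (1) holds.

**Sufficiency.** Assume (1). For $\theta\in(0,1)^n$, the chain of binomials has law
$$p_\theta(x)=\prod_i\binom{\ell_i(x)}{x_i}\theta_i^{x_i}(1-\theta_i)^{\ell_i(x)-x_i}.$$
Since $\log(p_\theta(x)/w_x)$ is affine in $x$, this law lies in $\mathcal M_{A,w}$. Its mean $m$ is determined recursively by $m_i=\theta_i\ell_i(m)$. For $\bar x$ in the interior of $P_n$, the choice $\theta_i=\bar x_i/\ell_i(\bar x)\in(0,1)$ gives $m=\bar x$.

By Birch's theorem the laws $p_\theta$ exhaust the model, and the MLE is
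$$\hat p_a(\bar x)=\prod_i\binom{\ell_i(a)}{a_i}\frac{\bar x_i^{\,a_i}\,(\ell_i(\bar x)-\bar x_i)^{\ell_i(a)-a_i}}{\ell_i(\bar x)^{\ell_i(a)}}.\tag{8}$$
This is a rational function of the data. ∎

## 7. Consequences

Throughout this section we write $y_i=\ell_i-x_i$.

### 7.1. Complete intersections and uniqueness of weights

**Corollary 8.** *Let $P$ be a lattice polytope whose lattice points affinely generate $\mathbb Z^n$. The following are equivalent:*

1. *$P$ has rational linear precision for some positive weights.*
2. *$P$ is a Nakajima polytope.*
3. *The affine toric variety $\operatorname{Spec}\mathbb C[S(P)]$ is a local complete intersection.*

*The weights are then unique up to $w_a\mapsto c\,t^aw_a$, with $c>0$ and $t\in\mathbb R^n_{>0}$. Moreover, the toric ideal of every model $\mathcal M_{A,w}$ of ML degree one has a quadratic Gröbner basis.*

*Proof.* Statements 1 and 2 are equivalent by Theorem 1 and [GS]. The equivalence of 2 and 3 is Nakajima's theorem [N]; see also [DHZ]. Nakajima polytopes have regular unimodular flag triangulations [HPPS], and these give quadratic Gröbner bases [St, Chapter 8].

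For uniqueness, observe that the functions $u_v$ for $P_n$ are the functions $u+kx_n$ with $k\ge0$ and $u+ky_n$ with $k\ge1$, where $u$ runs over the corresponding functions for $P_{n-1}$. By induction,
$$h_P=\prod_{i=1}^n\frac{1-z^{\ell_i}}{(1-z^{x_i})(1-z^{y_i})}.$$
The series $1-z^u$, for $u\in S(P)\setminus0$, are multiplicatively independent, as one sees from the lowest nonconstant term of a product. So the formal sum $\sum_i([\ell_i]-[x_i]-[y_i])$ of affine functions depends only on $P$. Therefore so does the function $\prod_i\ell_i!/(x_i!\,y_i!)$ on the lattice points of $P$. Now apply (1). ∎

### 7.2. Horn matrices and strict linear precision

Formula (8) is a Horn parametrization. The rows of its Horn matrix are the functions $x_i$, $y_i$ and $-\ell_i$, evaluated on $A$. The *minimal Horn matrix* is obtained by adding proportional rows and deleting zero rows [CC, DMS].

For an affine hyperplane $H$, let $r_H$ be the sum of those among these $3n$ functions that vanish on $H$. The minimal Horn matrix then consists of the nonzero $r_H$ and one negative constant row. Write $d_F$ for the lattice distance to a facet $F$. A *Bézier simploid* is a polytope lattice equivalent to a product $k_1\Delta_{n_1}\times\dots\times k_r\Delta_{n_r}$ of dilated standard simplices.

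**Lemma 9.** *(a) If $H$ is spanned by a facet $F$ of $P_n$, then $r_H=d_F$. Otherwise $r_H\le0$ on $P_n$.*

*(b) If $r_H=0$ for every $H$ not spanned by a facet, then $P_n$ is a Bézier simploid.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Among the hyperplanes not parallel to the last axis, only $\{x_n=0\}$ and $\{y_n=0\}$ are spanned by facets. For these, $r_H$ is $x_n$ and $y_n$ respectively. For the others, $r_H=0$.

Now let $H=H'\times\mathbb R$, and let $r'_{H'}$ denote the row for $P_{n-1}$. If $\ell_n$ does not vanish identically on $H'$, then $r_H=r'_{H'}$, and $H$ is spanned by a facet exactly when $H'$ is.

If $H'=\{\ell_n=0\}$, then $H$ is not spanned by a facet, and $r_H=r'_{H'}-\ell_n$. There are two cases:

- If $H'$ is not spanned by a facet of $P_{n-1}$, then $r_H\le-\ell_n$ on $P_n$. So $r_H$ is nonpositive and nonzero.
- If $H'$ is spanned by a facet $F'$, then $\ell_n=k\,d_{F'}$ for an integer $k\ge1$, and $r_H=(1-k)d_{F'}$.

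This proves (a).

Under the hypothesis of (b), the same case analysis shows that $P_{n-1}$ satisfies the hypothesis, and that $\ell_n$ is either constant or equal to some $d_{F'}$. By induction $P_{n-1}$ is a simploid. If $\ell_n$ is constant, then $P_n=P_{n-1}\times[0,\ell_n]$. Otherwise $\ell_n$ is a coordinate $s_0$ of a factor $k\Delta_m=\{s\ge0:s_0+\dots+s_m=k\}$. Writing $s_0=x_n+y_n$ replaces that factor by $k\Delta_{m+1}$. ∎

Part (a) answers the question of Clarke and Cox stated as [DDPS, Question 1].

**Corollary 10.** *If $\mathcal M_{A,w}$ has ML degree one, then the positive part of its minimal Horn matrix is the lattice distance matrix $(d_F(a))_{F,a}$. Distances are measured in the lattice affinely generated by $A$.*

Now let $P\subset\mathbb R^n$ be any $n$-dimensional lattice polytope. Put $A=P\cap\mathbb Z^n$ and $\beta_a(x)=\prod_Fd_F(x)^{d_F(a)}$. The polytope has *strict linear precision* if there are positive weights with
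$$\sum_aw_a\beta_a(x)\,a=x\sum_aw_a\beta_a(x)\qquad\text{for all }x\in P.$$

**Corollary 11 (the Clarke–Cox conjecture).** *A lattice polytope has strict linear precision if and only if it is a Bézier simploid.*

*Proof.* Simploids have strict linear precision by [GS, CC]. Conversely, suppose $(P,w)$ has it. For $x$ in the interior of $P$, the distribution proportional to $w_a\beta_a(x)$ lies in the model and has mean $x$. By Birch's theorem it is the MLE, which is therefore rational.

Apply Theorem 1 in the affine lattice $\Lambda\subset\mathbb Z^n$ generated by $A$. For $a,b\in A$ we have
$$\frac{\hat p_a(x)}{\hat p_b(x)}=\frac{w_a}{w_b}\prod_Fd_F(x)^{d_F(a)-d_F(b)}.$$
By (8), the left side has order $r_H(a)-r_H(b)$ along a hyperplane $H$. An affine function that vanishes on $H$ is determined by its differences on $A$. Hence $r_H=d_F$ if $H$ is spanned by a facet $F$, and $r_H=0$ otherwise.

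By Lemma 9, $P$ is a simploid with respect to $\Lambda$, and the $d_F$ are also its facet distances with respect to $\Lambda$. The facet distances of a simploid include a coordinate system for its lattice. These coordinates are integral on $\mathbb Z^n$, so $\Lambda=\mathbb Z^n$. ∎

### 7.3. Iterative proportional scaling

A *partition model* is a log-linear model whose design matrix consists of the indicator vectors of the blocks of several partitions of the states. All hierarchical and quasi-independence models are of this kind. Iterative proportional scaling (IPS) starts from the uniform distribution and runs through the partitions, rescaling each block to its observed mass.

**Corollary 12.** *A partition model has rational MLE if and only if it has a representation by partitions for which IPS reaches the MLE in one cycle, for all positive data.*

This was known for decomposable models, under the sufficient condition of [CLR], and for two-way quasi-independence models [CHP].

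*Proof.* One cycle of IPS is a rational function of the data, which gives one direction.

For the other, merge repeated columns and apply Theorem 1. Distinct $0/1$ vectors contain no three collinear points. So each $\ell_i$ takes only the values $0$ and $1$ on $A$, and
$$\{x_i=1\},\qquad\{y_i=1\},\qquad\{\ell_i=0\}$$
is a partition of $A$. We omit the last block if it is empty. The indicators of these $n$ partitions span the affine functions on $A$, so they represent the same model.

IPS starts at a distribution $p_\theta$ in the model. Suppose that before step $i$ we have $\theta_j=\hat\theta_j$ for all $j<i$. The three blocks then have masses
$$\theta_i\ell_i(\bar x),\qquad(1-\theta_i)\ell_i(\bar x),\qquad1-\ell_i(\bar x).$$
Step $i$ multiplies them by $\hat\theta_i/\theta_i$, by $(1-\hat\theta_i)/(1-\theta_i)$, and by $1$. This replaces $\theta_i$ by $\hat\theta_i$ and fixes the other parameters. After $n$ steps we have $p_{\hat\theta}$. ∎

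### 7.4. Recognition

**Corollary 13.** *Given the list $A$ and positive rational weights $w$, one can decide in polynomial time whether $\mathcal M_{A,w}$ has ML degree one.*

*Proof.* For a nonzero $v\in A-A$, put $B=\{a\in A:a-v\notin A\}$. Call $v$ *removable* if it is not parallel to the affine span of $B$, and there are $c>0$ and an affine function $\ell:B\to\mathbb Z_{\ge0}$ with
$$A=\{b+kv:b\in B,\ 0\le k\le\ell(b)\},\qquad w_{b+kv}=w_b\binom{\ell(b)}kc^k.$$
This can be tested by linear algebra and comparison of weights.

If $v$ is removable, the model consists of the laws obtained by drawing $b$ from a distribution in $\mathcal M_{B,w|_B}$ and then drawing $k$ from $\mathrm{Binomial}(\ell(b),\theta)$, with $\theta$ free. The likelihood factors accordingly. So $(A,w)$ has rational MLE exactly when $(B,w|_B)$ does.

By Theorem 1, if $|A|>1$ and the MLE is rational, then a removable vector exists. So we repeatedly test the at most $|A|^2$ candidates and pass from $A$ to $B$. The ML degree is one exactly when this process reaches a single point. ∎

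### 7.5. Lawrence lifts

**Corollary 14.** *Let $M$ be any integer matrix. The toric variety of the Lawrence lift of $M$ has ML degree one if and only if the nonzero columns of $M$, taken up to sign and repetition, are linearly independent.*

*Proof.* Each circuit $v$ of $M$ gives a minimal generator of degree $\sum_i|v_i|$ of the toric ideal of the Lawrence lift [St, Theorem 7.1]. By Corollary 8, ML degree one forces $\sum_i|v_i|\le2$ for all circuits. This is the stated condition.

Conversely, let $b_1,\dots,b_r$ be independent representatives of the nonzero columns. The model chooses a column from an arbitrary distribution and then tosses a coin. The coin has bias $\theta_j$, $1-\theta_j$ or $1/2$, according as the column is $b_j$, $-b_j$ or $0$. The parameters are free, so their MLEs are relative frequencies. ∎
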